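\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,bbm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\KK}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\LB}{\mathcal L^{\mathrm B}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fC}{\mathfrak C}
\newcommand{\one}{\mathbbm 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Local scaling limit of the critical loop soup]{Local Scaling Limit and Noise Structure of the Critical Loop Soup in Three, Four, and Five Dimensions}
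\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cai and Ding proved that for $d\in\{3,4,5\}$ the clusters of the critical loop soup on the metric graph of $\mathbb Z^d$ converge to a conformally invariant gluing of the Brownian loop soup, and that the gluing is not a function of the Brownian loops. We strengthen each part of their theorem.

The set of all chains of loops, which records the connections inside every subdomain at once, has a conformally invariant scaling limit that is strictly finer than the gluing. Given the Brownian loops, this limit is determined by its restriction to the complement of a compact set $H$ if $H$ has finite $(\frac d2+1)$-dimensional Hausdorff measure, and is not if $H$ has positive $(\frac d2+1)$-capacity. Consequently it is a noise in the sense of Tsirelson for $d=3,4$, but not for $d=5$. Everything in the limit beyond the Brownian loops is noise sensitive.
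\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A scaling limit of critical percolation may retain more or less information. One can keep the macroscopic clusters as closed sets or, following Schramm and Smirnov \cite{SS}, the crossings of all subdomains at once. The second description is local, and it leads to two questions. Is the limit determined by its restrictions to the two sides of a hypersurface? Which of its features survive when a small fraction of the microscopic variables is resampled? For planar Bernoulli percolation the answers are ``yes'' \cite{SS} and ``none'' \cite{BKS}, and the limit is a black noise in the sense of Tsirelson \cite{Ts}. We construct the local scaling limit of the critical loop soup in dimensions three, four and five, and answer both questions for it.

Let $\widetilde{\mathbb Z}^d\subset\mathbb R^d$ be the union of the edges of $\mathbb Z^d$, and let $\cL$ be the loop soup of intensity $\frac12$ of the canonical diffusion on this metric graph. A \emph{chain} is a connected union of finitely many loops, and two loops belong to the same \emph{cluster} if some chain contains both. Lupu \cite{Lu} introduced this model and identified its clusters with the sign clusters of the Gaussian free field (GFF). Its macroscopic loops converge to the Brownian loop soup $\LB$ of intensity $\frac12$ \cite{LW,SaSh}.

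Werner \cite{We} predicted that for $3\le d\le5$ the clusters converge as well. The one-arm and two-arm exponents in these dimensions are $\frac d2-1$ and $\frac d2+1$ (see \cite{CD1,CD3} and the references there). Drewitz, Pr\'evost and Rodriguez \cite{DPR} computed the Hausdorff dimension of all subsequential limits. Cai and Ding \cite[Theorem 1.1]{CD} settled the conjecture by proving the following.
\begin{itemize}
\item The macroscopic clusters converge, in the Hausdorff sense, to the classes of a random equivalence relation $\sim_{\mathrm g}$ on $\LB$.
\item This limit is conformally invariant.
\item The relation $\sim_{\mathrm g}$ is not measurable with respect to $\LB$.
\end{itemize}
Their limit tells which loops are connected, but not where the connections pass. A Schramm--Smirnov limit is proposed in \cite[Remark 1.5(2)]{CD} as a possible extension and is not proved there. The third assertion shows that there is some extra randomness, but not where it is carried or of what kind it is.

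\subsection{Main result}
We need the following notation.
\begin{itemize}
\item[$\blacktriangleright$] (Sets) Give $\Sp=\mathbb R^d\cup\{\infty\}$ the chordal metric. The \emph{size} of a set is its chordal diameter. Let $\KK$ be the space of non-empty compact subsets of $\Sp$ with the Hausdorff metric, and let $\KK_*$ consist of the connected ones of positive size. A \emph{collection} is a locally finite point measure on $\KK_*$, and collections carry the vague topology. Identifying loops with their ranges, we regard $\LB$ and $\cL_\delta:=\delta\cdot\cL$ as collections.

\item[$\blacktriangleright$] (Webs) The \emph{web} $\cW_\delta$ of $\cL_\delta$ is the closure in $\KK$ of the set of all its chains and all singletons. It is a point of the compact space of closed subsets of $\KK$, again with the Hausdorff metric. For a web $\cW$ and an open set $U$, put $\cW|_U=\{W\in\cW:W\subset U\}$.

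\item[$\blacktriangleright$] (Removability) Given a random pair $(\LB,\cW)$, a compact set $H\subset\Sp$ is \emph{removable} if $\cW$ is almost surely a measurable function of $(\LB,\cW|_{\Sp\setminus H})$. The set $H$ has \emph{positive $s$-capacity} if $\iint \mathrm{dist}(x,y)^{-s}\nu(dx)\nu(dy)<\infty$ for some probability measure $\nu$ on $H$.

\item[$\blacktriangleright$] (Resampling) The \emph{$p$-resampling} of a loop soup deletes each loop independently with probability $p$, and adds an independent soup of intensity $p/2$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $d\in\{3,4,5\}$. There is a coupling of $\LB$ with a random closed set $\cW\subset\KK$ with the following properties.
\begin{enumerate}
\item[(i)] (Scaling limit) As $\delta\downarrow0$, $(\cL_\delta,\cW_\delta)$ converges in law to $(\LB,\cW)$.
\item[(ii)] (Conformal invariance) The law of $(\LB,\cW)$ is invariant under all M\"obius transformations of $\Sp$.
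\item[(iii)] (Location of the extra randomness) A compact set is removable if its $(\frac d2+1)$-dimensional Hausdorff measure is finite. It is not removable if it has positive $(\frac d2+1)$-capacity.
\item[(iv)] (Noise sensitivity) Fix $p\in(0,1)$. Let $\cL'_\delta$ and $\cL'$ be $p$-resamplings of $\cL_\delta$ and $\LB$, and let $\cW'_\delta$ be the web of $\cL'_\delta$. For bounded continuous $\Phi$ and $\Psi$,
\[
\lim_{\delta\downarrow0}\EE\big[\Phi(\cL_\delta,\cW_\delta)\Psi(\cL'_\delta,\cW'_\delta)\big]=\EE\big[\bar\Phi(\LB)\bar\Psi(\cL')\big],
\]
where $\bar\Phi(\LB)=\EE[\Phi(\LB,\cW)\mid\LB]$, and similarly for $\Psi$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) Let $A_1,A_2\subset T$ be compact, for instance a tube with two marked faces. Consider the least $r$ such that some element of a web lies within distance $r$ of $T$ and comes within distance $r$ of both $A_1$ and $A_2$. This is a $1$-Lipschitz function of the web. So (i) gives the joint convergence of all tube crossings up to arbitrarily small deformations, as in \cite{SS}.

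(2) By (iii) and Frostman's lemma, the critical Hausdorff dimension for removability is exactly $\frac d2+1$. By (iv), however small $p$ is, the two webs are asymptotically independent given their Brownian loops.

(3) The convergence and conformal invariance of clusters in \cite{CD} are inputs to our proof, and we do not reprove them.
\end{remark}

The limit in Theorem \ref{thm:main} is strictly richer than that of \cite{CD}.

\begin{theorem}\label{thm:finer}
Write $\gamma\sim\gamma'$ if the loops $\gamma,\gamma'\in\LB$ are contained in a common element of $\cW$. Then $(\LB,\sim)$ has the law of $(\LB,\sim_{\mathrm g})$, and $\cW$ is not measurable with respect to $(\LB,\sim)$.
\end{theorem}

The \emph{root} of a loop is its lexicographically smallest point. Let $\mathfrak A$ be the algebra of subsets of $\mathbb R^d$ generated by the half-spaces $\{x_i<t\}$. For $A\in\mathfrak A$ with interior $A^\circ$, let $\cF_A$ be the completed $\sigma$-field generated by $\cW|_{A^\circ}$ and the loops of $\LB$ rooted in $A$. Call $X\in L^2$ \emph{additive} if $X=\sum_Q\EE[X\mid\cF_Q]$ for every finite partition of $\mathbb R^d$ into sets $Q\in\mathfrak A$.

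\begin{theorem}\label{thm:noise}
\textup{(1)} Disjoint sets in $\mathfrak A$ have independent $\sigma$-fields. For $d\in\{3,4\}$ one has $\cF_{A\cup A'}=\cF_A\vee\cF_{A'}$ for all $A,A'\in\mathfrak A$. For $d=5$ this fails for two complementary half-spaces.

\textup{(2)} For $d\in\{3,4,5\}$, the additive random variables generate $\sigma(\LB)$.
\end{theorem}

In the language of \cite{Ts}, for $d\in\{3,4\}$ the limit is a nonclassical noise whose classical part is the Brownian loop soup. For $d=5$, some of the extra randomness is carried by each hyperplane.

\subsection{Discussions}
Two refinements are not proved here. First, we expect that a compact set is removable exactly when its $(\frac d2+1)$-capacity vanishes. Theorem \ref{thm:main} leaves open the sets of zero capacity and infinite Hausdorff measure, all of which have dimension exactly $\frac d2+1$. Second, by analogy with \cite{GPS}, we expect (iv) to extend to $p=p(\delta)\to0$ as long as $p\gg\delta^{d/2-1}$.

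\smallskip
\noindent\textbf{Convention for constants.} The letters $c,C$ denote positive constants that may change between lines. They may depend on $d$ and on quantities already fixed, but never on $\delta$. We write $f\lesssim g$ for $f\le Cg$.

\section{Proof outline}

\subsection{Scaling limit and conformal invariance}
The loops of size greater than $\eps$ have finite total intensity, so the operator that adds them is invertible. Inverting it expresses the law of the clusters of the remaining small loops through the law of the full clusters, which converges by \cite{CD}. The clusters of small loops are themselves small. Hence the web is determined, up to a small error, by the large loops and by which pairs of them meet a common small cluster. The inversion formula commutes with M\"obius maps.

\subsection{Removable sets}
Cover $H$ by small balls, and let $Z$ count the balls reached by both of two given macroscopic clusters. The two-arm estimate bounds $\EE Z$. It does not make $\EE Z$ small in the borderline case, which includes hyperplanes in $\mathbb R^4$. We show that $\PP(Z>0)\to0$ nevertheless. An isoperimetric inequality of the type in \cite{Ta,BG} then shows that the loops inside the balls do not matter. To pass from discrete to limiting data off $H$, where \cite{SS} uses planarity, we use the restriction property and Lupu's two-point formula.

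\subsection{Sets of positive capacity}
As in \cite[Section 9]{CD}, we add one microscopic loop where two macroscopic clusters touch, now at a point of $H$. The task is to keep the laws before and after this change absolutely continuous. For this we represent the two clusters by two random walks, as in \cite{CD3}.

\subsection{Noise sensitivity}
We use the revealment method of Schramm and Steif \cite{SSt}. Large loops are always revealed, so we condition on them, and then find a range of intermediate sizes that carries little variance.

\smallskip
\noindent\textbf{Organization.} Section \ref{sec:prelim} lists the results we use, and Section \ref{sec:conn} proves estimates on connections. Sections \ref{sec:limit} and \ref{sec:conf} prove (i) and (ii). Sections \ref{sec:rem} and \ref{sec:nonrem} prove (iii) and Theorem \ref{thm:finer}. Section \ref{sec:noise} proves (iv) and Theorem \ref{thm:noise}.

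\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notions}
Throughout,
\[
a=\tfrac d2-1,\qquad b=\tfrac d2+1,\qquad N=\delta^{-1}.
\]
Let $B(x,r)$ be the open Euclidean ball and $B(r)=B(0,r)$. Statements about $\cL$ are in lattice units. Distances between rescaled objects are chordal, and on bounded sets they are comparable to Euclidean ones. A \emph{walk} is the diffusion on $\widetilde{\mathbb Z}^d$, and it \emph{exits} a ball when it first visits a vertex outside the ball. A family of loops \emph{joins} two sets if the sets intersect or some chain of the family meets both. We write $A_1\leftrightarrow A_2$ if $\cL$ joins them.

An event holds \emph{w.h.p.\ as $\eta\to0$} if the probability of its complement vanishes under $\lim_{\eta\to0}\limsup_{\delta\to0}$.

\subsection{Properties of loop soups}
Let $\mu,\mu_\delta,\mu_0$ be the intensity measures of $\cL,\cL_\delta,\LB$. Then $\mu_\delta\to\mu_0$ vaguely on $\KK_*$ (see \cite{SaSh} and \cite[Section 3.3]{CD}). The measure $\mu_0$ is M\"obius invariant: inversion turns Brownian motion into a time-changed Doob transform, and neither operation affects the loop measure on ranges. The root is continuous at $\mu_0$-almost every loop, and its distribution is absolutely continuous.

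We use the Mecke formula and the Harris inequality for Poisson processes \cite{LP}. We also use the \emph{restriction property}: given the loops of all clusters meeting a set, the other loops form the soup restricted to avoid that set and those clusters.

Let $\Lambda_\eps$ be the set of loops of size greater than $\eps$. We let $\eps$ range over a fixed sequence tending to $0$ on which $\mu_0(\partial\Lambda_\eps)=0$. Call a family of random loop configurations $\omega_\delta$ \emph{tame} if their laws have uniformly integrable densities with respect to those of $\cL_\delta$. Statements that hold w.h.p.\ pass to tame families. If $\Lambda$ is a M\"obius image of $\Lambda_\eps$, then $\cL_\delta\setminus\Lambda$ is tame, since it is $\cL_\delta$ conditioned on an event of probability bounded below. By the Mecke formula, adding an independent loop of law $\mu_\delta(\cdot\mid\Lambda)$ preserves tameness.

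\subsection{Relation to Gaussian free fields}
The occupation field $\mathbf L$ of $\cL$ equals $\phi^2/2$, where $\phi$ is the GFF on $\widetilde{\mathbb Z}^d$. The clusters are the sign clusters of $\phi$, and their signs are independent and uniform. Let $G_D$ be the Green function killed on $D$, and $G=G_\emptyset$. For vertices $x\ne y$ (see \cite{Lu,LJ}),
\begin{gather}
\PP(\text{the loops avoiding $D$ join $x$ and $y$})=\frac2\pi\arcsin\frac{G_D(x,y)}{\sqrt{G_D(x,x)G_D(y,y)}},\label{eq:lupu}\\
\int_{\ell\cap D=\emptyset}\mathbf L^\ell_x\,\mathbf L^\ell_y\,\mu(d\ell)=\tfrac12G_D(x,y)^2,\label{eq:LL}
\end{gather}
where $\mathbf L^\ell$ is the local time of $\ell$. Formula \eqref{eq:lupu} also holds with killing at vertices. An edge is \emph{open} if $\phi$ does not vanish on it. Given $\phi$ at the vertices, the edges are independent, and $\{x,y\}$ is closed with probability $\exp(-c(\phi_x\phi_y)_+)$.

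Let $\mathsf P_{x,y}$ be the measure on walks from $x$ to $y$, of total mass $G(x,y)$. Dynkin's isomorphism \cite{Dy} states that
\begin{equation}\label{eq:dynkin}
\EE\big[\phi_{x_1}\cdots\phi_{x_{2k}}\Psi(\mathbf L)\big]=\sum_{\text{pairings}}\int\EE\big[\Psi(\mathbf L+\mathbf L^{\eta_1}+\dots+\mathbf L^{\eta_k})\big]\prod_{i=1}^k\mathsf P_{y_i,z_i}(d\eta_i),
\end{equation}
where $\{y_i,z_i\}$ are the pairs. We write $\phi(h)=\sum_xh(x)\phi_x$.

\subsection{Results of Cai and Ding}
Let $\fC(\omega)$ be the collection of closures of the clusters of $\omega$.

\begin{proposition}\label{prop:input}
Let $d\in\{3,4,5\}$ and $1\le r<R$. The following hold uniformly in the centre of the balls.
\begin{enumerate}
\item[(a)] Some cluster crosses $B(R)\setminus B(r)$ with probability $\lesssim(r/R)^a$. Two distinct clusters do so with probability $\lesssim(r/R)^b$.
\item[(b)] With probability $\lesssim(r/R)^{d+c}$, this annulus is crossed by a cluster and a loop disjoint from it. The same bound holds for three distinct clusters.
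\item[(c)] Two independent walks, started in $B(r)$ and stopped when they exit $B(R)$, fail to be joined by an independent copy of $\cL$ with probability $\lesssim(r/R)^{2-a}$.
\item[(d)] For large integers $n$, $\PP(0\leftrightarrow2ne_1,\ e_1\leftrightarrow-2ne_1,\ 0\nleftrightarrow e_1)\ge cn^{1-3d/2}$.
\item[(e)] With probability at least $c$, the loops contained in $B(R)$ have a cluster with at least $cR^b$ vertices and capacity at least $cR^{d-2}$.
\item[(f)] For the soup with an arbitrary killing rate at the vertices,
\[
\PP\big(B(r)\leftrightarrow\partial B(10d^2r)\big)\lesssim r^{d-2}\max\nolimits_{y,z}\PP(y\leftrightarrow z),
\]
where $y$ and $z$ range over the outer vertex boundaries of $B(dr)$ and $B(10dr)$.
\item[(g)] $\fC(\cL_\delta)$ converges in law to a collection $\fC_0$ whose law is M\"obius invariant.
\end{enumerate}
\end{proposition}

Item (a) is \cite[Theorem 1.2]{CD1} and \cite[Lemma 4.7]{CD}. Item (b) is \cite[Lemmas 4.9 and 4.10]{CD}, (c) is \cite[Lemma 4.8]{CD}, (d) is \cite[Theorem 1.4]{CD3}, and (e) is \cite[Lemma 4.3]{CD}. Item (f) is \cite[(4.8)]{CD}, applied to the absorbing points that realize the killing; it comes from \cite{CD2}. Item (g) is \cite[Theorem 1.1]{CD}, since by (a) all clusters of size greater than a given $\rho$ lie in $B(R)$ w.h.p.\ as $R\to\infty$. We refer to these items by their letters.

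\section{Connecting probabilities}\label{sec:conn}

\subsection{Loops and clusters}
In this subsection $\rho>0$ is fixed.

\begin{lemma}\label{lem:miss}
W.h.p.\ as $\eta\to0$, whenever a loop and a cluster of $\cL_\delta$ have sizes greater than $\rho$ and distance less than $\eta$, the loop lies in the cluster.
\end{lemma}

\begin{proof}
We may assume that both lie in a fixed ball. Cover it by $C\eta^{-d}$ balls of radius $C\eta$. By (b), the failure probability is at most $C\eta^c$.
\end{proof}

The next lemma compares $\cL$ with a massive soup through the relative entropy of an exploration. This idea comes from \cite{DM,RSZ}. A related estimate, for mesoscopic cutoffs, is \cite[Corollary 4.13]{CD}.

\begin{lemma}\label{lem:small}
W.h.p.\ as $\eps\to0$, every cluster of $\cL_\delta\setminus\Lambda_\eps$ has size at most $\rho$.
\end{lemma}

\begin{proof}
A larger cluster crosses one of finitely many fixed annuli. So let $m$ be the restriction of $\mu$ to loops of Euclidean diameter at most $\eps n$. It suffices to show that a soup of intensity $m$ crosses $B(10d^2n)\setminus B(n)$ with a probability that vanishes as $n\to\infty$ and then $\eps\to0$.

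Let $T(\ell)$ be the total local time of $\ell$ at the vertices of $B(4dn)\setminus B(3dn)$, and let $\kappa=Kn^{-2}$. The soup of intensity $e^{-\kappa T}m$ is part of the soup killed at rate $\kappa$ on those vertices. By (f) and \eqref{eq:lupu}, its crossing probability is at most $C$ times the maximal probability that a walk crosses $B(4dn)\setminus B(3dn)$ alive. This tends to $0$ as $K\to\infty$, uniformly in large $n$.

Let $\mathcal H$ be the random set of all possible loops that meet $B(n)$ or a cluster meeting $B(n)$. The crossing event is determined by the loops of the soup in $\mathcal H$. Let $P$ and $P'$ be their laws under the intensities $m$ and $e^{-\kappa T}m$. By the restriction property,
\[
\log\frac{dP}{dP'}=\sum_{\ell}\kappa T(\ell)-\int_{\mathcal H}(1-e^{-\kappa T})\,dm,
\]
where the sum is over these loops. By the Mecke formula, the relative entropy is
\[
\int(\kappa T-1+e^{-\kappa T})\,P(\ell\in\mathcal H)\,m(d\ell)\le\kappa^2\int T^2\,P(\ell\in\mathcal H)\,m(d\ell).
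\]
Group the loops with $T>0$ by their diameter, in $[0,1]$ for $r=1$ and in $(r/2,r]$ for dyadic $r\ge2$. In each group $\int T^2dm\lesssim(n/r)^dr^4$, and $P(\ell\in\mathcal H)\lesssim(r/n)^a$ by (a). Since $4+a-d=2-a>0$, the entropy is at most $CK^2\eps^{2-a}$. Apply Pinsker's inequality, and let $\eps\to0$ and then $K\to\infty$.
\end{proof}

The following is a variant of \cite[Lemma 4.5]{CD}.

\begin{lemma}\label{lem:mass}
W.h.p.\ as $\theta\to0$, every loop of size greater than $\rho$ is joined, by loops contained in its $\rho$-neighbourhood, to all points of some set that has at least $\theta N^b$ vertices and, in lattice units, capacity at least $\theta N^{d-2}$.
\end{lemma}

\begin{proof}
By the Mecke formula we may consider one loop independent of the soup. Outside a set of small measure, it lies in $B(RN)$ and has between $N^2/R$ and $RN^2$ steps. Started at a uniform time, its first $N^2/2R$ steps then have a law dominated by a constant times that of a walk from a uniform vertex of $B(RN)$. It therefore suffices to treat a walk run until it has moved by $\rho'N$, for an arbitrary fixed $\rho'>0$.

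Fix a large constant $K$ and an integer $k$, and put $n=\rho'N/2kK$. For $j\le k$ let $x_j$ be the first vertex visited at distance at least $jKn$ from the start. The balls $B(x_j,n)$ are disjoint. Given the past, with probability at least $c$ the loops in $B(x_j,n)$ have a cluster as in (e), and the walk hits it before exiting $B(x_j,Kn/2)$. All $k$ trials fail with probability at most $(1-c)^k$, and $k$ is arbitrary.
\end{proof}

Distinct clusters may touch in the limit, but the connections within a cluster do not need the touching points.

\begin{lemma}\label{lem:avoid}
Let $V\subset\mathbb R^d$ be bounded and open, and suppose that $\mu_0$-almost every loop in $\overline V$ lies in $V$. Let $E$ be the union of $\Sp\setminus V$ and the closures of the clusters of $\cL_\delta$ not contained in $V$. W.h.p.\ as $\eta\to0$, any two loops of size greater than $\rho$ in a common cluster contained in $V$ lie in a common chain at distance greater than $\eta$ from $E$.
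\end{lemma}

\begin{proof}
Let $E^\eta$ be the closed $\eta$-neighbourhood of $E$. The notation $o(\cdot)$ refers to $\delta\to0$ followed by $\eta\to0$. For $\rho'>0$ let $\mathcal M$ be the set of possible loops of size greater than $\rho'$ that avoid $E$ and meet $E^\eta$. For any $\eta'$, such a loop is within $\eta+\eta'$ of $\Sp\setminus V$, or within $\eta$ of a disjoint cluster of size greater than $\eta'$. By the assumption on $V$ and Lemma \ref{lem:miss}, $\cL_\delta\cap\mathcal M=\emptyset$ w.h.p. The number of loops of size greater than $\rho'$ is uniformly integrable, so the restriction property gives $\EE[\mu_\delta(\mathcal M)]=o(1)$.

Fix $\rho_1>0$. Call a pair of vertices $x,y$ at distance greater than $\rho_1$ from $E$ \emph{bad} if it is joined by the loops avoiding $E$ but not by those avoiding $E^\eta$. By \eqref{eq:lupu}, the expected number of bad pairs at mutual distance at most $\rho'$ is at most $C\rho'^2N^{d+2}$, with $C$ independent of $\rho'$. Any other pair is bad with conditional probability at most $Cg(x,y)$ given $E$, where $g=G_E-G_{E^\eta}$. This follows from \eqref{eq:lupu}, since the denominator there decreases when $D$ grows. Let $T(\ell)$ be the total local time of $\ell$ at vertices. Summing over these other pairs, \eqref{eq:LL} gives
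\[
\sum g^2\le\sum\big(G_E^2-G_{E^\eta}^2\big)\le2\int_{\mathcal M}T^2\,d\mu_\delta\le CN^4\mu_\delta(\mathcal M)^{1/2}.
\]
There are at most $CN^{2d}$ pairs, so $\EE\sum g=o(N^{d+2})$ by the Cauchy--Schwarz inequality. As $\rho'$ is arbitrary, the expected number of bad pairs is $o(N^{d+2})$.

By the first paragraph we can choose $\rho_1<\rho$ so that, with probability close to one, all loops of size greater than $\rho$ avoiding $E$ are at distance greater than $3\rho_1$ from it. If two of them violate the conclusion, Lemma \ref{lem:mass} with $\rho_1$ in place of $\rho$ produces $\theta^2N^{2b}=\theta^2N^{d+2}$ bad pairs. Markov's inequality finishes the proof.
\end{proof}

\subsection{Local two-arm probabilities}
By (a), fix $L\ge10$ such that an annulus of ratio $L/2$ is crossed with probability at most $\frac12$. If $A_1,A_2\subset B(2r/L)$ are deterministic, the Harris inequality gives
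\begin{equation}\label{eq:local}
\PP\big(\text{the loops contained in $B(r)$ do not join $A_1,A_2$}\big)\le2\,\PP(A_1\nleftrightarrow A_2).
\end{equation}
Indeed, if in addition no cluster crosses $B(r)\setminus B(2r/L)$, then $A_1\nleftrightarrow A_2$. The same bound holds for sets outside $B(Lr)$ and the loops avoiding $B(r)$.

An edge is \emph{central} for a vertex $v$ if it meets $B(v,3)$. For $r\ge6$ let $\mathsf T_M(v,r)$ be the event that both of the following hold:
\begin{itemize}
\item $|\phi|\le M$ at the vertices of $B(v,4)$;
\item the open non-central edges inside $B(v,r)$ have two distinct components that cross from $B(v,4)$ to the complement of $B(v,r-1)$.
\end{itemize}
For $r<6$ let it be the sure event. The event decreases in $r$ and depends only on the occupation field in $B(v,r)$.

\begin{lemma}\label{lem:twoarm}
Let $\xi$ be a linear combination, of variance at most $1$, of the values of $\phi$ at vertices outside $B(v,r)$. Then $\EE[1+\xi^8;\mathsf T_M(v,r)]\le C(M)(1+r)^{-b}$.
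\end{lemma}

\begin{proof}
We may take $r$ large. We first bound the probability. Given $\phi$ at the vertices, closing all central edges has probability at least $c(M)$, independently of the other edges. After this, two vertices $z,z'\in B(v,4)$ have open paths to distance $r-1$ and are not connected inside $B(v,r)$. If their clusters are distinct, we use (a).

It remains to bound the probability that $z\leftrightarrow z'$, but not inside $B(v,r)$. By \eqref{eq:dynkin} it is at most
\[
\int\big(4\,\mathbf L^\eta_z\,\mathbf L^\eta_{z'}\big)^{-1/2}\,\PP\big(\cL+\eta\text{ does not connect $z,z'$ inside }B(v,r)\big)\,\mathsf P_{z,z'}(d\eta).
\]
Only paths that leave $B(v,r-1)$ contribute. Cut $\eta$ at its first visit to a neighbour of $z$ and at its exit from $B(v,r/2L)$, and do the same for the reversed path. The two extreme pieces have exponential local times at $z$ and $z'$, independent of the rest, so the weight integrates to a constant. The middle piece has mass $\lesssim r^{2-d}$. The other two pieces are independent walks that are not joined by the loops in $B(v,r/2)$. By \eqref{eq:local} and (c), the total is $\lesssim r^{2-d}r^{a-2}=r^{-b}$.

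Now let $u(r)$ be the supremum over $\xi$ of the expectation in the lemma. Let $K$ be large, and let $D$ consist of the vertices of $B(v,r/K)$ and their neighbours. Then $\xi'=\EE[\xi\mid\phi|_D]$ involves only vertices outside $B(v,r/K)$, and $\xi-\xi'$ is independent of $\mathsf T_M(v,r/K)$.

Moreover $\Var\xi'\le CK^{2-d}$. To see this, consider the orthogonal projections onto the spans of the field on $D$ and outside $B(v,r)$. They act on coefficients by hitting distributions, so their product contracts total variation by a factor $CK^{2-d}$. The spectral radius of this product is the squared maximal correlation between the two spans.

Consequently
\[
u(r)\le C(M)(r/K)^{-b}+CK^{-4(d-2)}u(r/K),
\]
with constants independent of $K$. Since $4(d-2)>b$, iterating with a large $K$ proves the lemma.
\end{proof}

\section{Scaling limit}\label{sec:limit}

In this section $\Lambda=f(\Lambda_\eps)$ for a fixed M\"obius map $f$, so that $\mu_\delta|_\Lambda\to\mu_0|_\Lambda$ weakly. For a collection $\fC$ and a loop $\gamma$, define $\fC\oplus\gamma$ by replacing all members of $\fC$ that meet $\gamma$ with one new member, their union with $\gamma$. This union is compact by local finiteness. On the metric graph, $\fC(\omega+\gamma)=\fC(\omega)\oplus\gamma$ for almost every $\gamma$.

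\begin{lemma}\label{lem:add}
Let $\omega_\delta$ be tame, and let $\gamma_\delta$ be independent of it with law $\mu_\delta(\cdot\mid\Lambda)$. Suppose that $\fC(\omega_\delta)\to\fC$ and $\gamma_\delta\to\gamma$ in probability. For each member $C$ of $\fC$ with approximants $C_\delta$, the indicator of $C_\delta\cap\gamma_\delta\ne\emptyset$ converges in probability to that of $C\cap\gamma\ne\emptyset$. Moreover $\fC(\omega_\delta+\gamma_\delta)\to\fC\oplus\gamma$ in probability, and the new member converges to the new member.
\end{lemma}

\begin{proof}
If $C$ and $\gamma$ are disjoint, so are their approximants for small $\delta$. Otherwise the distance between the approximants tends to zero, and Lemma \ref{lem:miss} for the tame family $\omega_\delta+\gamma_\delta$ shows that they meet. The rest follows, because members of size at most $\rho$ move the new member by at most $\rho$.
\end{proof}

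\begin{proposition}\label{prop:invert}
The collection $\fC^\Lambda_\delta:=\fC(\cL_\delta\setminus\Lambda)$ converges in law. Its limit $\fC_0^\Lambda$ satisfies, for every bounded continuous $\Phi$,
\begin{equation}\label{eq:invert}
\EE\,\Phi(\fC_0^\Lambda)=e^{\mu_0(\Lambda)}\sum_{k\ge0}\frac{(-1)^k}{k!}\int_{\Lambda^k}\EE\,\Phi(\fC_0\oplus\gamma_1\oplus\dots\oplus\gamma_k)\,\mu_0^{\otimes k}(d\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda=\mu_\delta(\Lambda)$ and $A\Psi(\fC)=\int_\Lambda\Psi(\fC\oplus\gamma)\mu_\delta(d\gamma)$. The operator $A$ has norm at most $\lambda$ on bounded measurable functions. Since $\cL_\delta\cap\Lambda$ is a Poisson process independent of $\cL_\delta\setminus\Lambda$,
\[
\EE\,\Psi(\fC(\cL_\delta))=\EE\,(e^{A-\lambda}\Psi)(\fC^\Lambda_\delta).
\]
Taking $\Psi=e^{\lambda-A}\Phi$ gives \eqref{eq:invert} at mesh $\delta$. Each term converges by (g) and $k$ applications of Lemma \ref{lem:add}, and the series is dominated. The family $\fC_\delta^\Lambda$ is tight by tameness.
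\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\Gamma^\Lambda_\delta$ be the graph on $\cL_\delta\cap\Lambda$ in which two loops are adjacent if they intersect or meet a common member of $\fC^\Lambda_\delta$. Let $\cV_\delta^\Lambda\subset\KK$ consist of all singletons and of the unions of the connected vertex sets of this graph. Define $\Gamma_0^\Lambda$ and $\cV_0^\Lambda$ in the same way from $\LB\cap\Lambda$ and an independent $\fC_0^\Lambda$.

A loop $\gamma'$ is adjacent to $\gamma$ exactly when it meets the new member of $\fC^\Lambda_\delta\oplus\gamma$. So Proposition \ref{prop:invert} and Lemma \ref{lem:add} show that the graphs converge, and
\begin{equation}\label{eq:V}
(\cL_\delta\cap\Lambda,\cV_\delta^\Lambda)\to(\LB\cap\Lambda,\cV_0^\Lambda)\quad\text{in law.}
\end{equation}

The distance between $\cW_\delta$ and $\cV_\delta^\Lambda$ is at most the largest size of a member of $\fC_\delta^\Lambda$. Indeed, a chain with no loop in $\Lambda$ lies in one member, so it is close to a singleton. In any other chain the loops in $\Lambda$ form a connected vertex set, and every other loop lies in a member that meets one of them. Conversely, a connected vertex set is completed to a chain by adding chains inside such members.

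Since $\Lambda\supset\Lambda_{C\eps}$, Lemma \ref{lem:small} shows that this distance is small w.h.p.\ as $\eps\to0$. The pairs $(\cL_\delta,\cW_\delta)$ are tight. By \eqref{eq:V}, every subsequential limit $(\LB,\cW)$ satisfies
\begin{equation}\label{eq:ident}
\big(\LB\cap f(\Lambda_\eps),\cV_0^{f(\Lambda_\eps)}\big)\to(\LB,\cW)\quad\text{in law as }\eps\to0.
\end{equation}
Hence the limit is unique.
\end{proof}

From now on a superscript $\eps$ stands for $\Lambda_\eps$. The next lemma translates discrete statements into statements about $\cW$.

\begin{lemma}\label{lem:dict}
Suppose that $(\cL_\delta,\cW_\delta)\to(\LB,\cW)$ almost surely along a sequence, and write $\gamma_\delta$ for the approximant of $\gamma\in\LB$.
\begin{enumerate}
\item With probability tending to one, $\gamma\sim\gamma'$ if and only if $\gamma_\delta$ and $\gamma'_\delta$ lie in the same cluster.
\item For a finite set $S\subset\LB$, the web of $\cL_\delta\setminus\{\gamma_\delta:\gamma\in S\}$ converges in probability to $\cW^{-S}:=\{W\in\cW:\gamma\not\subset W\text{ for all }\gamma\in S\}$.
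\end{enumerate}
Both statements also hold for tame families.
\end{lemma}

\begin{proof}
(1) A subsequential limit of chains containing $\gamma_\delta$ and $\gamma_\delta'$ contains $\gamma$ and $\gamma'$. Conversely, if $\gamma\sim\gamma'$, some macroscopic cluster comes arbitrarily close to both approximants. It contains them by Lemma \ref{lem:miss}.

(2) Chains converging to an element of $\cW^{-S}$ eventually use no $\gamma_\delta$ with $\gamma\in S$. For the other inclusion we use the Mecke formula and (a). W.h.p.\ as $\eta\to0$, no $\ell\in\cL_\delta\cap\Lambda_\eps$ has its root within $\eta$ of a cluster of $\cL_\delta\setminus\{\ell\}$ of size greater than $\eps/2$. So a limit of chains not using $\gamma_\delta$ cannot contain $\gamma$.
\end{proof}

\section{Conformal invariance}\label{sec:conf}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
A M\"obius map $f$ preserves $\mu_0$ and the law of $\fC_0$, and it commutes with $\oplus$. By \eqref{eq:invert}, $f(\fC_0^{\eps})$ has the law of $\fC_0^{f(\Lambda_\eps)}$. Hence $f$ maps $(\LB\cap\Lambda_\eps,\cV_0^{\eps})$ to a pair with the law of $(\LB\cap f(\Lambda_\eps),\cV_0^{f(\Lambda_\eps)})$. Let $\eps\to0$, and use \eqref{eq:ident} for the identity and for $f$.
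\end{proof}

\section{Removable sets}\label{sec:rem}

Let $H$ be compact with finite $b$-dimensional Hausdorff measure. By conformal invariance we may assume that $H\subset\mathbb R^d$. Let $\cG_H$ be the completed $\sigma$-field generated by $(\LB,\cW|_{\Sp\setminus H})$.

Fix $\eps_0$ and indices $i<j$. Order the loops of $\cL_\delta\cap\Lambda_{\eps_0}$ by their roots. Let $\gamma_1,\gamma_2$ be the $i$-th and $j$-th loops, and $K_1,K_2$ their clusters. Let $F_\delta$ be the indicator that these loops exist and $K_1=K_2$, and define $F_0$ likewise from $\sim$. All events involving $K_1,K_2$ include the existence of the two loops. The main step is to show that $F_0$ is $\cG_H$-measurable.

\subsection{The loops near $H$ do not matter}
For each small $s$, fix a finite cover of $H$ by balls $B(x_k,r_k)$ with $x_k\in H$, $r_k<s$ and $\sum_kr_k^b\le C$. Put $B_k=B(x_k,2r_k)$. Let $Z_s$ be the number of $k$ such that $K_1\ne K_2$ and both clusters meet $B_k$. By (a),
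\begin{equation}\label{eq:EZ}
\EE Z_s\le C_*\quad\text{for small }\delta,
\end{equation}
where $C_*$ does not depend on $s$.

\begin{lemma}\label{lem:notouch}
$Z_s=0$ w.h.p.\ as $s\to0$.
\end{lemma}

\begin{proof}
Let $\mathsf A_t$ be the event that $K_1\ne K_2$ and that both meet $B(z,t)$ for some $z\in H$. Let $q=\inf_t\limsup_\delta\PP(\mathsf A_t)$. Since $\{Z_s>0\}\subset\mathsf A_{2s}$, it suffices to show that $q=0$. Suppose that $q>0$. The event $\{Z_s>0\}$ contains $\mathsf A_t$ for $t=\min_kr_k$, so $\limsup_\delta\PP(Z_s>0)\ge q$ for every $s$.

Let $\tau<q/4$, and choose $t$ with $\limsup_\delta\PP(\mathsf A_t)<q+\tau$. Let $O$ be the union of the balls $B(z,t)$, $z\in H$, that meet $K_1$. Reveal the loops in $\Lambda_{\eps_0}$, the loops of $K_1$, and all loops not contained in $O$. Call the resulting $\sigma$-field $\cG$. It contains $\mathsf A_t$, because a chain from $\gamma_2$, stopped at its first loop meeting $O$, consists of revealed loops. Given $\cG$, the unrevealed loops form a Poisson process of intensity at most $\mu_\delta$.

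Let $\mathsf N\in\cG$ be the event that no ball $B(z,\eta)$, $z\in H$, meets both $K_1$ and a revealed loop outside $K_1$. For $\eta<t/2$, such a loop has size bounded below. By Lemma \ref{lem:miss} we can fix $\eta$ with $\PP(\mathsf N^c)<q/4$ for small $\delta$.

On $\mathsf A_t\cap\mathsf N$, given $\cG$, the variable $Z_s$ is a sum of indicators of increasing events. The $k$-th event requires the unrevealed loops to cross $B(x_k,\eta)\setminus B_k$. By (a), for small $s$ its conditional probability $p_k$ is at most $\frac12$. The Harris inequality gives
\[
\PP(Z_s=0\mid\cG)\ge\prod\nolimits_k(1-p_k)\ge4^{-\EE[Z_s\mid\cG]}\quad\text{on }\mathsf A_t\cap\mathsf N.
\]
Take a small $\delta$ with $\PP(Z_s>0)\ge q-\tau$. As $\{Z_s>0\}\subset\mathsf A_t$, we have $\PP(\mathsf A_t,Z_s=0)\le2\tau$ and $\PP(\mathsf A_t\cap\mathsf N)\ge q/2$. Jensen's inequality and \eqref{eq:EZ} now give $2\tau\ge\frac q2\,4^{-2C_*/q}$. This is false for small $\tau$.
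\end{proof}

Inequalities of the following kind are due to Talagrand \cite{Ta} and to Bobkov and G\"otze \cite{BG}. We include the short proof.

\begin{lemma}\label{lem:iso}
Let $f$ be a $[0,1]$-valued function of independent variables $\omega_1,\dots,\omega_n$, and let $f^{(k)}$ be its value after $\omega_k$ is resampled. Put $m_k(f)=\EE[(f-f^{(k)})_+^2\mid\omega]$ and $I(u)=u(1-u)$. Then
\[
I(\EE f)\le\EE\sqrt{I(f)^2+2\textstyle\sum_km_k(f)}.
\]
\end{lemma}

\begin{proof}
For $n=1$ we have $I(\EE f)=\EE[I(f)+m_1(f)]$. Also $(I+m)^2\le I^2+2m$, since $I\le\frac14$ and $m\le1$.

For the induction step let $\EE_n$ integrate over $\omega_n$, and put $g=\EE_nf$. The case $n=1$ gives $I(g)\le\EE_n\sqrt{I(f)^2+2m_n(f)}$. Convexity gives $\sqrt{m_k(g)}\le\EE_n\sqrt{m_k(f)}$ for $k<n$. Insert these bounds in the inequality for $g$ and use Minkowski's inequality.
\end{proof}

Let $\omega_k$ consist of the loops contained in $B_k$ and in no earlier $B_{k'}$, and let $\omega_*$ consist of all other loops. Suppose that $F_\delta=0$ and that resampling $\omega_k$ makes $F_\delta=1$. Following the new chain from each end up to its first loop in the resampled family, we see that $K_1$ and $K_2$ both meet $B_k$. Hence $\sum_km_k(1-F_\delta)\le Z_s$. Applying Lemma \ref{lem:iso} given $\omega_*$, we get
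\begin{equation}\label{eq:var}
\EE\Var(F_\delta\mid\omega_*)\le\EE\sqrt{2Z_s}\le\sqrt{2C_*\PP(Z_s>0)}.
\end{equation}
By Lemma \ref{lem:notouch}, this vanishes as $\delta\to0$ and then $s\to0$.

\subsection{Passing to the limit}

\begin{proposition}\label{prop:F}
$F_0$ is $\cG_H$-measurable.
\end{proposition}

\begin{proof}
By tightness, we may work along a sequence $\delta\to0$ in a coupling where $\cL_\delta$, $\cW_\delta$ and all $\fC_\delta^\eps$ converge almost surely. Fix $\tau>0$, and fix $s$ so that \eqref{eq:var} is at most $\tau^2$ for small $\delta$.

\textbf{Step 1: exploring from outside.} Let $V$ be the open $t$-neighbourhood of $H$, with $t$ so small that $V\subset\bigcup_kB(x_k,r_k)$. Excluding countably many $t$, we may assume that almost surely no loop of $\LB$ and no member of any $\fC_0^\eps$ has maximal distance exactly $t$ from $H$. Using Lemma \ref{lem:small}, choose $\eps<\eps_0$ so small that:
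\begin{itemize}
\item every loop of size at most $\eps$ in $V$ lies in some $B_k$;
\item the event $\mathsf G$ that no member of $\fC_0^\eps$ meets both $H$ and $\Sp\setminus V$ has probability at least $1-\tau$.
\end{itemize}
Call the loops in $\Lambda_\eps$ \emph{large} and the others \emph{small}. A member of $\fC_\delta^\eps$ is \emph{outer} if it is not contained in $V$. Let $E_\delta$ be the union of $\Sp\setminus V$ and the outer members. Then $E_\delta\to E_0$, where $E_0$ is defined in the same way.

Let $\mathcal E_\delta$ be the $\sigma$-field generated by the large loops and the loops of the outer members. It determines $\omega_*$, so
\begin{equation}\label{eq:E}
\|F_\delta-\EE[F_\delta\mid\mathcal E_\delta]\|_1\le\tau.
\end{equation}
Given $\mathcal E_\delta$, the remaining loops form the soup of small loops avoiding $E_\delta$.

\textbf{Step 2: discretizing the outside.} Let $\eta<\eta'$ be small, with $\eta'$ almost surely not the distance between two Brownian loops. Partition $\KK$ into finitely many sets of diameter less than $\eta$, whose boundaries almost surely contain neither $E_0$ nor a large loop. Pick one element in each set, and let $\widehat A$ be the element picked in the set containing $A$.

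Let $\Gamma'_\delta$ be the graph in which two large loops are adjacent if their distance is less than $\eta'$ or they meet a common outer member. Let $\Xi_\delta$ record $\widehat E_\delta$, the ordered list of the $\widehat\gamma$ for large $\gamma$, the positions of $\gamma_1,\gamma_2$ in this list, and $\Gamma'_\delta$. This variable takes countably many values. By Lemma \ref{lem:add}, $\PP(\Xi_\delta\ne\Xi_0)\to0$.

Let $S=\LB\cap\Lambda_\eps$. By Lemma \ref{lem:dict}(2), each member of $\fC_0^\eps$ belongs to $\cW^{-S}$, and each element of $\cW^{-S}$ other than a singleton lies in a member. So $\Xi_0$ is unchanged if the outer members are replaced by the elements of $\cW^{-S}$ not contained in $V$. On $\mathsf G$ these elements avoid $H$. Thus $\Xi_0$ agrees on $\mathsf G$ with a $\cG_H$-measurable variable.

\textbf{Step 3: recovering the graph.} Enlarge $\Gamma'_\delta$ to $\Gamma''_\delta$ by making $\gamma,\gamma'$ adjacent if some chain of small loops, at distance greater than $\eta$ from $\widehat E_\delta$, comes within $2\eta'$ of both $\widehat\gamma$ and $\widehat\gamma'$. We claim that $\PP(\Gamma''_\delta\ne\Gamma_\delta^\eps)\le\tau$ for small $\delta$, if first $\eta'$ and then $\eta$ are chosen small enough.

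Two large loops whose limits intersect are adjacent in both graphs with probability tending to one. With probability close to one, all other pairs are at distance greater than some fixed $\rho$, and we take $\eta'<\rho/10$. Consider such a pair $\gamma,\gamma'$.

Suppose that it is adjacent in $\Gamma''_\delta$. Then a member of $\fC_\delta^\eps$ of size greater than $\rho/3$ comes within $3\eta'$ of both loops. By Lemma \ref{lem:miss}, applied to the small loops together with one large loop, it meets both. So the pair is adjacent in $\Gamma_\delta^\eps$.

Conversely, suppose that both loops meet a member $C$ that is not outer. By Lemma \ref{lem:small} there is $\rho'>0$ such that, with probability close to one, $C$ contains loops of size greater than $\rho'$ within $\eta'$ of $\gamma$ and within $\eta'$ of $\gamma'$. By Lemma \ref{lem:avoid} for the tame family $\cL_\delta\setminus\Lambda_\eps$, these lie in a chain at distance greater than $2\eta$ from $E_\delta$. So the pair is adjacent in $\Gamma''_\delta$. This proves the claim.

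\textbf{Step 4: conclusion.} The loops used in Step 3 avoid $E_\delta$, so their conditional law given $\mathcal E_\delta$ depends only on $\widehat E_\delta$. The conditional probability that $\gamma_1,\gamma_2$ are connected in $\Gamma''_\delta$ is therefore $g_\delta(\Xi_\delta)$ for a deterministic function $g_\delta$. Since $F_\delta$ indicates that they are connected in $\Gamma^\eps_\delta$, the claim and \eqref{eq:E} give $\|F_\delta-g_\delta(\Xi_\delta)\|_1\le2\tau$.

Along a subsequence $g_\delta\to g$ pointwise. By Lemma \ref{lem:dict}(1), $\|F_0-g(\Xi_0)\|_1\le2\tau$. So $F_0$ is within $3\tau$ in $L^1$ of a $\cG_H$-measurable variable, and $\tau$ is arbitrary.
\end{proof}

\begin{proof}[Proof of the first half of Theorem \ref{thm:main}(iii)]
By Proposition \ref{prop:F}, the relation $\sim$ is almost surely a fixed measurable function of $(\LB,\cW|_{\Sp\setminus H})$. Let $S$ consist of the loops of $\LB\cap\Lambda_{\eps_0}$ other than $\gamma_1,\gamma_2$. By the Mecke formula and Lemma \ref{lem:dict}(2), the law of $(\LB\setminus S,\cW^{-S})$ is absolutely continuous with respect to that of $(\LB,\cW)$. So the same function applies to this pair, and its argument $(\LB\setminus S,\cW^{-S}|_{\Sp\setminus H})$ is $\cG_H$-measurable.

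By Lemma \ref{lem:dict}(1), the value of the function tells whether $\gamma_1,\gamma_2$ are adjacent in the limit of $\Gamma_\delta^{\eps_0}$. Hence $\cV_0^{\eps_0}$ is $\cG_H$-measurable, and so is its limit $\cW$ as $\eps_0\to0$.
\end{proof}

\section{Extra randomness on sets of positive capacity}\label{sec:nonrem}

Let $H$ have positive $b$-capacity. A compact subset of a removable set is removable. So, after passing to a subset and dilating, we may assume that $H\subset B(\theta)$ for a small constant $\theta$, and that $H$ carries a probability measure $\nu$ with bounded potential $\int|x-y|^{-b}\nu(dy)$. For $v\in\mathbb Z^d$ put $\nu_v=\nu(\delta v+[0,\delta)^d)$. Then
\begin{equation}\label{eq:pot}
N^b\sum\nolimits_v\nu_v(1+|v-x|)^{-b}\le C\quad\text{for all }x\in\mathbb Z^d.
\end{equation}

\subsection{Two clusters seen from a touching point}
Let $u_1,u_2\in\mathbb Z^d$ with $|u_i|\le2$. For a vertex $x$ put $z_i=x+u_i$, and let $C_i$ be the cluster of $z_i$. Let $e$ be the equilibrium measure of the set of vertices in $B(x,N)$, and put
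\[
m(C)=\sum\nolimits_{y\in C}e(y)|\phi_y|,\qquad w_x=|\phi_{z_1}\phi_{z_2}|\,m(C_1)\,m(C_2)\,\one_{C_1\ne C_2}.
\]
The measure $\sum_ye(y)\mathsf P_{z_i,y}$ is the law of a walk $\eta_i$ from $z_i$, stopped at its last visit to a vertex of $B(x,N)$. On the event that $z_1\leftrightarrow y_1$, $z_2\leftrightarrow y_2$ and $z_1\nleftrightarrow z_2$, the product of the four field values is positive, and only one pairing contributes to \eqref{eq:dynkin}. Therefore
\begin{equation}\label{eq:palm}
\EE[w_x\Psi(\mathbf L)]=\EE\big[\Psi(\mathbf L+\mathbf L^{\eta_1}+\mathbf L^{\eta_2});\ \eta_1\nleftrightarrow\eta_2\big].
\end{equation}
Let $q_N=\EE w_x$, and let $\QQ_x$ be the probability measure with density $w_x/q_N$.

\begin{lemma}\label{lem:palm}
For large $N$, the points $u_1,u_2$ can be chosen so that:
\begin{enumerate}
\item $q_N\ge cN^{a-2}$;
\item $\QQ_x[m(C_i)^2]\le CN^{2a}$, and $\QQ_x[\phi_v^2]\le C$ for every vertex $v$;
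\item $\QQ_x\big(\mathsf T_M(v,|v-x|/10)\big)\le C(M)(1+|v-x|)^{-b}$ if $|v-x|\le3\theta N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Express the probability in (d) by \eqref{eq:dynkin}, with the weight $\prod(2\mathbf L)^{-1/2}$ over the four points. Cut each of the two paths at its first visit to a neighbouring vertex and at its exit from $B(n)$. The local times of the first piece at its starting point and of the last piece at its end point are exponential, so the weight integrates to a constant. Each last piece has mass $\lesssim n^{2-d}$.

Hence there are $u_1,u_2$ from which two walks, stopped when they exit $B(n)$, are not joined with probability at least $cn^{1-3d/2+2(d-2)}=cn^{a-2}$. Take $n$ to be a large multiple of $N$. With probability at least $\frac12$ neither walk returns to $B(N)$ afterwards. Now (1) follows from \eqref{eq:palm}.

(2) Condition on $C_2$ and the field on it, with $z_1\notin C_2$. Off $D=\overline{C_2}$, the field is a GFF with covariance $G_D$; write $\EE^D$ for its expectation. Averaging over the signs of clusters and using Wick's formula,
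\[
\EE^D\big[|\phi_{z_1}|m(C_1)\big]=G_De(z_1),\qquad
\EE^D\big[|\phi_{z_1}|m(C_1)^3\big]\le\EE^D\big[\phi_{z_1}\phi(e)^3\big]\le3\Var(\phi(e))\,G_De(z_1).
\]
Since $\Var\phi(e)\lesssim N^{2a}$, this gives the first bound. For $v\notin D$ we have $G_D(z_1,v)G_D(v,y)\le G_D(v,v)G_D(z_1,y)$, so
\[
\EE^D\big[|\phi_{z_1}|m(C_1)\phi_v^2\big]=\EE^D\big[\phi_{z_1}\phi(e)\phi_v^2\big]\le3G(v,v)\,G_De(z_1).
\]
This bounds $\QQ_x[\phi_v^2;v\notin C_2]$. Exchanging $C_1$ and $C_2$ completes the proof of (2).

(3) We may assume that $r=|v-x|$ is large. Extract three pieces from each $\eta_i$:
\begin{itemize}
\item the \emph{inner} piece ends at the exit from $B(x,r/2L)$;
\item the \emph{middle} piece runs from the exit from $B(x,r/2)$ to the last visit to a vertex of $B(x,3Lr)$;
\item the \emph{outer} piece runs between the subsequent exits from $B(x,6Lr)$ and $B(x,N/2)$.
\end{itemize}
In \eqref{eq:palm}, the event $\mathsf T=\mathsf T_M(v,r/10)$ depends only on the middle pieces and the loops meeting $B(v,r/10)$. If $\eta_1\nleftrightarrow\eta_2$, then the inner pieces are not joined by the loops in $B(x,r/2)$, and the outer pieces are not joined by the loops avoiding $B(x,2r)$. These three families of loops are independent.

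By \eqref{eq:local} and (c), the inner event has probability $\lesssim r^{a-2}$. Given the walks up to the start of the outer pieces, these pieces are walks conditioned on an event of probability at least $c$, and they avoid $B(x,2Lr)$. So the outer event has conditional probability $\lesssim(r/N)^{2-a}$.

Given the inner pieces, the $i$-th middle piece has law $\sum_{u,y}h_i(u)e'(y)\mathsf P_{u,y}$. Here $e'$ is the equilibrium measure of $B(x,3Lr)$, and $h_i\lesssim r^{1-d}$ is an exit distribution of $B(x,r/2)$. All pairings in \eqref{eq:dynkin} contribute non-negatively, so the conditional probability of $\mathsf T$ is at most
\[
\EE\big[\phi(h_1)\phi(h_2)\phi(e')^2;\mathsf T\big].
\]
We have $\Var\phi(h_i)\lesssim r^{2-d}$ and $\Var\phi(e')\lesssim r^{d-2}$. By Lemma \ref{lem:twoarm}, this expectation is at most $C(M)r^{-b}$. Multiplying the three bounds and dividing by $q_N$ proves (3).
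\end{proof}

\subsection{Adding one loop}

\begin{proof}[Proof of the second half of Theorem \ref{thm:main}(iii)]
For $x$ with $\nu_x>0$, put
\[
Y_x=N^b\sum\nolimits_v\nu_v\one_{\mathsf T_M(v,|v-x|/10)}.
\]
Let $\mathsf G_x$ be the event that $0<w_x\le M^4N^{2a}$, that $|\phi|\le M-2$ at the vertices of $B(x,4)$, and that $Y_x\le M'$. By Lemma \ref{lem:palm} and \eqref{eq:pot}, we can fix $M$ and then $M'$ so that $\QQ_x(\mathsf G_x)\ge\frac12$. Then
\[
\PP(\mathsf G_x)\ge q_N/(2M^4N^{2a})\ge cN^{-b}.
\]

Let $\mathcal S_x$ be the set of loops in $B(x,3)$ that visit both $x+u_1$ and $x+u_2$ and have local time at most $1$ at each vertex. Its $\mu$-measure lies between two positive constants. Define a measure on pairs $(\omega,\omega^+)$, with $\omega^+=\omega+\ell$, by
\[
\Pi=N^b\sum\nolimits_x\nu_x\,\one_{\mathsf G_x}(\omega)\,\PP(d\omega)\,\one_{\mathcal S_x}(\ell)\,\mu(d\ell).
\]
Its mass is at least $c$. We claim that both marginals have bounded densities with respect to $\PP$.

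The first density is at most $CN^b\sum_v\nu_v\one_{\mathsf G_v}$. If it is non-zero, some $\mathsf G_x$ occurs. Since $\mathsf G_v$ implies $\mathsf T_M(v,|v-x|/10)$, the density is then at most $CY_x\le CM'$.

By the Mecke formula, the second density at $\omega^+$ is
\[
N^b\sum\nolimits_v\nu_v\,\#\{\ell\in\omega^+\cap\mathcal S_v:\omega^+-\ell\in\mathsf G_v\}.
\]
Each cardinality is at most one, because a second loop in $\mathcal S_v$ would join $v+u_1$ and $v+u_2$. Suppose that $x$ and $v$ both contribute, through $\ell_x$ and $\ell_v$, with $|v-x|\ge60$. Inside $B(v,|v-x|/10)$, the configurations $\omega^+-\ell_x$ and $\omega^+-\ell_v$ differ only by $\ell_v$. This loop affects only the central edges of $v$, and it raises $|\phi|$ by at most $\sqrt2$. So $\mathsf T_M(v,|v-x|/10)$ occurs in $\omega^+-\ell_x$. For $|v-x|<60$ this is trivially true. The density is thus at most $Y_x(\omega^+-\ell_x)\le M'$, which proves the claim.

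Normalize $\Pi$ and rescale by $\delta$. Along a subsequence, the loops and webs of $\omega$ and $\omega^+$ converge jointly to pairs $(\LB,\cW^-)$ and $(\LB,\cW^+)$ with the same loops. Both pairs have laws absolutely continuous with respect to that of $(\LB,\cW)$. The added loop lies within $C\delta$ of $H$, so $\cW^-|_{\Sp\setminus H}=\cW^+|_{\Sp\setminus H}$.

On the other hand, the added loop joins two distinct clusters $C_1,C_2$ of diameter at least $N/2$. By Lemma \ref{lem:small}, each contains a macroscopic loop. By Lemma \ref{lem:dict}(1), the limits of these two loops lie in a common element of $\cW^+$ but not of $\cW^-$. So $\cW^-\ne\cW^+$, and $H$ is not removable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finer}]
By Lemma \ref{lem:dict}(1), $\sim$ is the limit of the relation of lying in the same cluster, restricted to macroscopic loops. That limit is $\sim_{\mathrm g}$; see \cite[Sections 5.3 and 9]{CD}.

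For the second assertion, take $\Pi$ as above with $H$ a closed ball. By (b) and the bounded density, $C_1$ and $C_2$ are the only macroscopic clusters of $\omega$ that meet the added loop, with probability tending to one. By (a) and Lemmas \ref{lem:small} and \ref{lem:mass}, with probability close to one both lie in $B(CN)$ and have capacity at least $cN^{d-2}$. So, for a suitable $\eps$, an independent loop $\gamma$ of law $\mu_\delta(\cdot\mid\Lambda_\eps)$ meets both with probability at least $c$.

Condition on this event, and add $\gamma$ to $\omega$ and to $\omega^+$. The two resulting families are tame. Their limits have the same loops and the same relation $\sim$. Their limiting webs differ, because by Lemma \ref{lem:dict}(2) removing $\gamma$ from them gives $\cW^-$ and $\cW^+$.
\end{proof}

\section{Noise sensitivity and factorization}\label{sec:noise}

For dyadic $s$, partition $\mathbb R^d$ into \emph{cells}: the dyadic cubes of side $s$ in $[-1/s,1/s)^d$, and the complement of this box. The families of loops rooted in different cells are independent. Let $\pi_k$ be the orthogonal projection onto the sums of functions that each depend on at most $k$ cells. It commutes with conditioning on the loops in any deterministic set.

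Fix a continuous $\Phi$ with $|\Phi|\le1$. Put $F=\Phi(\cL_\delta,\cW_\delta)$, and let $\EE_\eps$ denote conditional expectation given $\cL_\delta\cap\Lambda_\eps$.

\begin{lemma}\label{lem:degree}
For every $k$, $\ \lim_{\eps\to0}\limsup_{s\to0}\limsup_{\delta\to0}\|\pi_k(F-\EE_\eps F)\|_2=0$.
\end{lemma}

\begin{proof}
Fix $\tau>0$. For $\eps'<\eps$, call a loop \emph{large}, \emph{medium} or \emph{small} according as it lies in $\Lambda_\eps$, in $\Lambda_{\eps'}\setminus\Lambda_\eps$, or outside $\Lambda_{\eps'}$. Let $\EE_{\eps,\eps'}$ integrate over the medium loops. All bounds below are for small $s$ and then small $\delta$.

\textbf{Step 1.} We show that for every small $\eps$ there is $\eps'$ such that
\[
h:=\pi_k(\EE_{\eps,\eps'}F-\EE_\eps F)\quad\text{satisfies}\quad\|h\|_2\le2\tau.
\]
By Section \ref{sec:limit}, for small $\eps$ the variable $F$ is within $\tau/2$ in $L^2$ of a function of the large loops and $\Gamma_\delta^\eps$. Let $\Sigma$ be the intersection of $\overline{B(R)}$ with a uniformly shifted grid of coordinate hyperplanes of mesh $\rho'$. Guess that two large loops are adjacent if their distance is less than $\rho$, or if both meet a member of $\fC_\delta^\eps$ that meets $\Sigma$. Choose $R$ large, $\rho$ small, and then $\rho'$ small. With probability close to one, loops at distance less than $\rho$ are adjacent by Lemma \ref{lem:miss}, and a member meeting two more distant loops meets $\Sigma$. So the guess gives a variable $\widetilde F$ with $|\widetilde F|\le1$ and $\|F-\widetilde F\|_2\le\tau$.

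To compute $\widetilde F$, reveal $\Sigma$ and all large and medium loops. Then query cells one at a time, where a query reveals the small loops rooted in the cell. A cell is queried when it is within $\eps'$ of $\Sigma$, or of a chain of revealed small and medium loops that meets $\Sigma$. Let $J$ be the final set of queried cells, and $\mathcal A$ the $\sigma$-field of everything revealed. Then $\widetilde F$ is $\mathcal A$-measurable, and $J$ is independent of the large loops. By (a) and the random shift, $\varrho=\max_Q\PP(Q\in J)$ is as small as we wish if $\eps'$ is small.

We now argue as in \cite{SSt}. Condition on the large loops. Then $h$ is a centred function of the small loops, with Hoeffding decomposition $\sum_{1\le|S|\le k}h_S$ over sets $S$ of cells. Put $h_j=\sum_{|S|=j}h_S$. Given $\mathcal A$, regard $h_j$ as a function of the unqueried cells. Its constant term is $\EE[h_j\mid\mathcal A]$, and its part of degree $j$ is the sum of the $h_S$ with $|S|=j$ and $S\cap J=\emptyset$. By orthogonality,
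\[
\|\EE[h_j\mid\mathcal A]\|_2^2\le\sum\nolimits_{|S|=j}\|h_S\|_2^2\,\PP(S\cap J\ne\emptyset)\le k\varrho\|h_j\|_2^2.
\]
Average over the large loops. Since $h$ is an orthogonal projection of $F$,
\[
\|h\|_2^2=\EE[hF]\le\tau\|h\|_2+\|\EE[h\mid\mathcal A]\|_2\le(\tau+k\sqrt\varrho)\|h\|_2.
\]
Choosing $\eps'$ with $k\sqrt\varrho\le\tau$ completes Step 1.

\textbf{Step 2.} Choose $\eps_1>\dots>\eps_{n+1}$ so that Step 1 applies to each pair $(\eps_i,\eps_{i+1})$. Let $\EE_Q$ integrate over the loops rooted in $Q$, and put $g_Q=\pi_k(F-\EE_QF)$. Then $\sum_Q\|g_Q\|_2^2\le k$. Given the loops rooted in $Q$, the function $g_Q$ is an orthogonal projection of $F-\EE_QF$, so its conditional second moment is at most $4$.

Let $\mathsf M^i_Q$ be the event that a loop of $\Lambda_{\eps_{i+1}}\setminus\Lambda_{\eps_i}$ is rooted in $Q$. Then $\max_Q\PP(\mathsf M_Q^i)=o(1)$. Apply the Efron--Stein inequality to these loops, cell by cell. Bound each conditional variance by comparing $g_Q$ with its value when they are absent from $Q$. This gives
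\[
\|\pi_k(F-\EE_{\eps_i,\eps_{i+1}}F)\|_2^2\le2\sum\nolimits_Q\EE[g_Q^2;\mathsf M_Q^i]+o(1).
\]
The expected number of cells containing two roots of loops in $\Lambda_{\eps_{n+1}}$ is $o(1)$. So the right-hand sides sum over $i\le n$ to at most $2k+o(1)$, and one of them is at most $3k/n$. For that $i$, Step 1 gives
\[
\|\pi_k(F-\EE_{\eps_i}F)\|_2\le2\tau+\sqrt{3k/n}.
\]
The left-hand side can only decrease when $\eps_i$ is replaced by a smaller number. Since $\tau$ and $n$ are arbitrary, the lemma follows.
\end{proof}

Put $\Phi^\eps_\delta=\EE_\eps\Phi(\cL_\delta\cap\Lambda_\eps,\cV_\delta^\eps)$, and define $\Phi_0^\eps$ likewise. Section \ref{sec:limit} gives three facts.
\begin{itemize}
\item Lemma \ref{lem:degree} holds with $\Phi_\delta^\eps$ in place of $\EE_\eps F$.
\item Whenever the large loops converge almost surely, $\Phi_\delta^\eps\to\Phi_0^\eps$ in probability. This follows from Lemma \ref{lem:add} by coupling the $\fC_\delta^\eps$ independently of the large loops.
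\item $\Phi_0^\eps\to\bar\Phi$ in $L^2$ as $\eps\to0$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
Let $T_p$ be the self-adjoint Markov operator of $p$-resampling. It is a tensor product over the cells, and each factor contracts centred functions by a factor $1-p$ \cite[Chapter 20]{LP}. Hence
\[
\|T_p(F-\Phi_\delta^\eps)\|_2\le\|\pi_k(F-\Phi_\delta^\eps)\|_2+2(1-p)^k.
\]
By Lemma \ref{lem:degree}, the left-hand side vanishes as $\delta\to0$ and then $\eps\to0$. The same is true for $\Psi$. So the expectation in (iv) is approximated by $\EE[\Phi^\eps_\delta(\cL_\delta)\Psi^\eps_\delta(\cL'_\delta)]$. This tends to $\EE[\Phi^\eps_0(\LB)\Psi^\eps_0(\cL')]$ as $\delta\to0$, and then to $\EE[\bar\Phi(\LB)\bar\Psi(\cL')]$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noise}]
(1) The set $\cW_\delta|_{A^\circ}$ is a function of the loops rooted in $A$. Restriction of webs to $A^\circ$ is continuous for the Fell topology, and restriction to the loops rooted in $A$ is almost surely continuous. So independence passes to the limit.

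Let $d\le4$. Let $H$ be the closure in $\Sp$ of a finite union of coordinate hyperplanes that divides $\mathbb R^d$ into boxes $Q$, such that $A$ and $A'$ are unions of these boxes. Since $d-1\le b$, the set $H$ is removable. The elements of $\cW$ are connected, so $\bigvee_Q\cF_Q=\cG_H$, which is the whole $\sigma$-field. If $A''$ is a union of the boxes, then $\cF_{A''}$ contains $\bigvee_{Q\subset A''}\cF_Q$ and is independent of $\bigvee_{Q\not\subset A''}\cF_Q$. Hence it equals $\bigvee_{Q\subset A''}\cF_Q$. Apply this to $A$, $A'$ and $A\cup A'$.

For $d=5$, two complementary half-spaces generate $\cG_H$, where $H$ is the closure of their common boundary. This set has dimension $4>b=\frac72$, so it is not removable.

(2) Compensated sums over the loops of $\LB$ are additive and generate $\sigma(\LB)$. Conversely, let $X$ be additive and put $X'=X-\EE[X\mid\LB]$. By independence, conditioning on $\LB$ preserves $\cF_Q$-measurability. So for every $s$ we can write $X'=\sum_QX_Q$, a finite sum over cells with $X_Q\in L^2(\cF_Q)$.

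Approximate each $X_Q$ in $L^2$ by a bounded continuous function of the data generating $\cF_Q$. The discrete version of the sum lies in the range of $\pi_1$. Since $X'$ is orthogonal to $\Phi_0^\eps$, letting $\delta\to0$ gives
\[
\big|\EE[X'\Phi(\LB,\cW)]\big|\le\|X'\|_2\limsup_{\delta\to0}\|\pi_1(F-\Phi_\delta^\eps)\|_2.
\]
By Lemma \ref{lem:degree}, the right-hand side vanishes as $s\to0$ and then $\eps\to0$. As $\Phi$ is arbitrary, $X'=0$.
\end{proof}

\end{document}
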